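\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qab}{\QQ^{\mathrm{ab}}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spv}{\mathfrak{sp}(V)}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fw}{\mathfrak w}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\title{Galois generic Jacobians of every dimension\\ with only one prime of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $g\geq 1$ we write down a hyperelliptic curve of genus $g$ over $\QQ$ which has good reduction outside $2$ and whose Jacobian has open Galois image in $\GSp_{2g}(\widehat\ZZ)$. In particular, there are abelian varieties over $\QQ$ of every dimension with geometric endomorphism ring $\ZZ$ and with exactly one prime of bad reduction. By the theorem of Fontaine and Abrashkin this number of primes is least possible. The $2$-adic images of our curves have level bounded independently of $g$.
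\end{abstract}

\section{Introduction}

A principally polarized abelian variety of dimension $g\geq 1$ over $\QQ$ is called Galois generic if the Galois representation on its torsion points has open image in $\GSp_{2g}(\widehat\ZZ)$. This article answers the following question: how few primes of bad reduction can a Galois generic abelian variety of dimension $g$ have? Fontaine \cite{Fo} and Abrashkin \cite{Ab} proved that there is at least one. We show that, for every $g$, the single prime $2$ suffices. The examples are Jacobians of curves
\[
y^2=(x^N-2)\,h(x),
\]
where $N$ is a power of $2$ and $h$ divides $x^N-1$.

By Faltings' proof \cite{Fa} of the Shafarevich conjecture, only finitely many abelian varieties of given dimension over $\QQ$ have good reduction outside a given finite set $S$. Hence Hilbert's irreducibility theorem, which is the usual source of generic examples, is not available once $S$ is fixed. The classical examples of large dimension with $S$ fixed are factors of Jacobians of Fermat curves and of modular curves, and they have many endomorphisms. Curves with good reduction outside $2$ were listed by Ogg \cite{Og} in genus one and by Merriman and Smart \cite{MS,Sm} in genus two. We do not know of an earlier proof, for any finite set $S$, that Galois generic abelian varieties with good reduction outside $S$ exist in unbounded dimension.

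Good reduction of our curves comes from the fact that the differences of the branch points are units outside $2$. Configurations of this kind were constructed by Anderson and Ihara \cite{AI}, and later by Roberts \cite{Ro}. The same units govern the Galois action on the $4$-torsion of the Jacobian. We prove that enough of them are independent modulo squares, and we then generate a congruence subgroup by taking commutators. Section \ref{sec:results} compares this with earlier methods for proving that a Galois image is large.

The paper is organized as follows. In section \ref{sec:prelim} we describe the Galois action on the $4$-torsion by explicit matrices, and in section \ref{sec:results} we state the results. Section \ref{sec:kummer} contains the number theory. There we show that three specific units are not squares, and we deduce in Proposition \ref{prop:kummer} two properties of the image modulo $4$. Section \ref{sec:group} is group theory. In Proposition \ref{prop: group} we show that these two properties force the image to be open. We conclude in section \ref{sec:proofs}.

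We regard $\overline\QQ$ as a subfield of $\mathbb C$. We write $G_k$ for the absolute Galois group of a subfield $k$ of $\overline\QQ$, and $\Qab$ for the maximal abelian extension of $\QQ$. Further $\zeta_n=e^{2\pi i/n}$, and $\mu_n$ is the group generated by $\zeta_n$. We identify a subset of a finite set with its characteristic function with values in $\FF_2$.

\section{Geometric preliminaries}\label{sec:prelim}

This section fixes the notation for Jacobians and for their torsion points. Let $f\in\ZZ[x]$ be monic and separable of degree $2g+1$, with set of roots $R$. Let $C$ be the smooth projective curve defined by $y^2=f(x)$ and let $J$ be its Jacobian. Both have good reduction at every odd prime modulo which $f$ is separable. The Weil pairing gives representations
\[
\rho_\ell:G_\QQ\to\GSp_{2g}(\ZZ_\ell),\qquad \rho=\prod_\ell\rho_\ell:G_\QQ\to\GSp_{2g}(\widehat\ZZ),
\]
whose multiplier is the cyclotomic character. We denote by $\Gamma(2^n)$ the kernel of the reduction map $\Sp_{2g}(\ZZ_2)\to\Sp_{2g}(\ZZ/2^n\ZZ)$.

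We equip $\FF_2^R$ with the form $(u,v)=\sum_{e\in R}u(e)v(e)$, and we write $\one$ for the constant function $1$. A vector $v$ is even if $(\one,v)=0$. Let $V$ be the space of even vectors. Since $|R|$ is odd, the form is alternating and non-degenerate on $V$. For $w\in \FF_2^R$ we put
\[
[w]=w+(\one,w)\one\in V.
\]
There is the standard identification $J[2]=V$, compatible with the pairings, under which the class of $(e,0)-\infty$ corresponds to $P_e=[\{e\}]$.

The Lie algebra $\spv$ consists of the self-adjoint endomorphisms of $V$. We identify it with the space of symmetric $R\times R$ matrices $X$ over $\FF_2$ such that $X\one=0$. Such a matrix is determined by its off-diagonal entries, and these can be prescribed freely subject to symmetry. For $u,v\in V$ we define $u\wedge v=uv^t+vu^t\in\spv$. It holds
\begin{equation}\label{eq:wedge}
[X,u\wedge v]=Xu\wedge v+u\wedge Xv,\qquad X\in\spv .
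\end{equation}
For subspaces $U,U'$ of $V$, let $U\wedge U'$ be the span of the $u\wedge u'$ with $u\in U$ and $u'\in U'$. The space $V\wedge V$ consists of those $X$ for which the form $(Xu,v)$ is alternating, and by \eqref{eq:wedge} it is an ideal of $\spv$.

Let $K=\QQ(R,i)$. For $\sigma\in G_K$ we write $\rho_2(\sigma)\equiv 1+2X_\sigma \pmod 4$. Then $X_\sigma\in\spv$, since $\sigma$ fixes $i$. Thus
\[
\fw=\{X_\sigma:\sigma\in G_K\}
\]
is a subspace of $\spv$. For $a\in K^\times$ we define $\chi_\sigma(a)\in\FF_2$ by $\sigma\sqrt a=(-1)^{\chi_\sigma(a)}\sqrt a$. The off-diagonal entries of $X_\sigma$ are
\begin{equation}\label{eq:entries}
X_\sigma(e,e')=\chi_\sigma(e-e'),\qquad e\neq e'.
\end{equation}
Indeed, if $2Q=P_e$, then $X_\sigma P_e=\sigma Q-Q$. The $2$-descent map of $J$ is given by evaluating the functions $x-e'$, see Schaefer \cite{Sc}. This means that $(\sigma Q-Q,P_{e'})=\chi_\sigma(e-e')$. Finally $(XP_e,P_{e'})=X(e,e')$ for any $X\in\spv$.

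\section{Statement of the results}\label{sec:results}

We now define the curves, and we state and discuss our results. Let $g\geq1$ and let $N$ be the largest power of $2$ with $N\leq 2g$. The binary expansion of $2g$ takes the form
\[
2g=N+\sum_{q\in I}q,
\]
where $I$ is a set of powers $q$ of $2$ with $2\leq q<N$. We define
\begin{equation}\label{eq:curve}
C_g:\quad y^2=(x^N-2)(x-1)\prod_{q\in I}(x^q+1).
\end{equation}
The polynomial on the right is separable of degree $2g+1$. Let $J_g$ be the Jacobian of $C_g$, with associated representations $\rho_\ell$ and $\rho$.

\medskip
\noindent{\bf Theorem.} \emph{For every $g\geq1$, the curve $C_g$ has genus $g$ and good reduction outside $2$. Moreover the following statements hold.}
\begin{itemize}
\item[(i)] \emph{If $g\geq 2$, then $\rho_2(G_\QQ)$ contains $\Gamma(2^{205})$.}
\item[(ii)] \emph{For every $g\geq 1$, the group $\rho(G_\QQ)$ is open in $\GSp_{2g}(\widehat\ZZ)$.}
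\end{itemize}

We made no attempt to optimize the exponent $205$. What matters is that it does not depend on $g$. The theorem settles the question of the introduction.

\medskip
\noindent{\bf Corollary.} \emph{Let $g\geq 1$.}
\begin{itemize}
\item[(i)] \emph{The least number of primes of bad reduction of a Galois generic abelian variety of dimension $g$ over $\QQ$ is one. The same holds for abelian varieties of dimension $g$ with geometric endomorphism ring $\ZZ$.}
\item[(ii)] \emph{The Galois group of the maximal pro-$2$ extension of $\QQ$ unramified outside $2$ and $\infty$ acts on the $2$-adic Tate module of $J_g$ through an open subgroup of $\GSp_{2g}(\ZZ_2)$.}
\item[(iii)] \emph{For all but finitely many primes $\ell$, the extension $\QQ(J_g[\ell^\infty])$ of $\QQ$, which is unramified outside $2$, $\ell$ and $\infty$, has Galois group $\GSp_{2g}(\ZZ_\ell)$.}
\end{itemize}

We compare our method with the known criteria for the Galois image of a hyperelliptic Jacobian to be large. Zarhin \cite{Za} showed that $\mathrm{End}(J_{\overline\QQ})=\ZZ$ if $f$ has degree $n\geq5$ and Galois group $S_n$ or $A_n$. Hall \cite{Ha} obtains large images from $\mathrm{End}(J_{\overline\QQ})=\ZZ$ and a prime of semistable reduction with toric rank one. Anni and Dokchitser \cite{AD} prescribe the inertia action at several odd primes. Closest to our approach is the work of Yelton \cite{Ye1,Ye2}, who studies the $2$-adic image through its congruence filtration. He bounds its level when there are suitable odd primes at which pairs of roots of $f$ collide. None of these criteria applies to $C_g$, since here the Galois group of $f$ is a $2$-group and all odd primes are good. Our Galois elements come instead from the Kummer theory of global units, and we know them only modulo $4$.

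Galois representations with open image which are ramified at only one prime were constructed by Greenberg \cite{Gr} and by Ray \cite{Ra}, on using the structure of pro-$p$ Galois groups and deformation theory respectively. Those constructions do not provide representations of geometric origin, in contrast to Corollary (ii).

We point out that we do not bound the exceptional primes in Corollary (iii) uniformly in $g$. The reason is that we pass from Theorem (i) to Theorem (ii) by a general result of Cadoret \cite{Ca}.

\section{Square classes of units in radical extensions}\label{sec:kummer}

The goal of this section is Proposition \ref{prop:kummer}, which contains all that we need to know about $\fw$. We prepare it by two lemmas.

From now on $f$ is the polynomial in \eqref{eq:curve} and $g\geq2$, so that $N\geq4$. We write $\zeta=\zeta_N$, and we denote by $\alpha=2^{1/N}$ and $\beta=2^{1/4}$ the positive real roots. Then $K=\QQ(\zeta,\alpha)$, and $R$ is the disjoint union of
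\[
B=\alpha\mu_N\qquad\text{and}\qquad A=R\cap\mu_N.
\]
The set $A$ has odd cardinality, it contains $1$ but not $-1$, and $A\setminus\{1\}$ is stable under $\xi\mapsto-\xi$. We view $\FF_2^B$ as a subspace of $\FF_2^R$, and we write $\one_B$ for the characteristic function of $B$. There is an orthogonal decomposition
\[
V=V_A\oplus V_B,
\]
where $V_A$ consists of the even vectors supported on $A$, and where $V_B=\{[w]:w\in\FF_2^B\}$ consists of the even vectors which are constant on $A$. We have $\dim V_B=N$. The components of $v\in V$ are denoted by $v_A$ and $v_B$.

We identify $\ZZ/N\ZZ$ with $B$ by $j\mapsto\zeta^j\alpha$, and with $\mu_N$ by $j\mapsto\zeta^j$. For $0\leq n\leq N$, let $\cP_n$ be the space of functions $\ZZ/N\ZZ\to\FF_2$ spanned by the functions $j\mapsto\binom jr$ with $0\leq r<n$. It has dimension $n$. Lucas' congruence shows that these functions are well defined, and that for $n\mid N$ the space $\cP_n$ consists of all functions of period $n$.

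\begin{lemma}\label{lem:flag}
The spaces $\cP_n$ have the following properties.
\begin{itemize}
\item[(i)] They are the only subspaces of $\FF_2^{\ZZ/N\ZZ}$ which are stable under translations, and $\cP_n^\perp=\cP_{N-n}$.
\item[(ii)] They are the only subspaces of $\FF_2^B$ which are stable under $\mathrm{Gal}(K/\QQ)$.
\item[(iii)] The pointwise products $dd'$ with $d,d'\in\cP_{N/2+1}$ span $\FF_2^{\ZZ/N\ZZ}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $\cP_n$ is stable under all substitutions $j\mapsto aj+b$, since $\binom{aj+b}{r}$ is an integer-valued polynomial in $j$ of degree at most $r$. Under the action of any $N$-cycle, the space $\FF_2^{\ZZ/N\ZZ}$ is isomorphic to $\FF_2[t]/(t-1)^N$, which has exactly $N+1$ submodules. This gives (i).

Since $x^N-2$ is irreducible, there is $\tau\in\mathrm{Gal}(K/\QQ)$ with $\tau\alpha=\zeta\alpha$. Complex conjugation fixes $\alpha$, and hence we may assume that $\tau\zeta=\zeta^a$ with $a\equiv1\pmod 4$. Then $\tau$ acts on $B$ by $j\mapsto aj+1$. This is an $N$-cycle, because $1+a+\dots+a^{n-1}$ has the same $2$-adic valuation as $n$. We obtain (ii). Finally, (iii) follows from $\binom j{N/2+r}\equiv\binom j{N/2}\binom jr\pmod 2$ for $0\leq r<N/2$.
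\end{proof}

The next lemma is the arithmetic input of our proof.

\begin{lemma}\label{lem:squares}
The following numbers are not squares in $K$.
\begin{itemize}
\item[(i)] The number $\sqrt2-1$, if $N\in\{4,8\}$.
\item[(ii)] The number $\beta-1$, if $N\geq16$.
\item[(iii)] The number $(1-\xi)/(1+\xi)$, if $N\geq 16$ and $\xi$ is a primitive $N$-th root of unity.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k\subseteq\Qab$ be a field containing $\zeta$ and $\zeta_8$. Then $\alpha^{N/2}=\sqrt2\in k$, while $\beta\notin k$ since $\QQ(\beta)$ is not normal. Thus $k(\alpha)/k$ is cyclic of degree $N/2$. It follows that if $c\in k$ is a square in $k(\alpha)$, then $c$ or $c\sqrt2$ is a square in $k$. Similarly, if $c\in k(\beta)$ is a square in $k(\alpha)$, then $c$ or $c/\beta$ is a square in $k(\beta)$. We shall also use that a totally real number with conjugates of both signs is not a square in $\Qab$.

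(i) We take $k=\QQ(\zeta_8)$. The number $\sqrt2-1$ has conjugates of both signs. A square root of $2-\sqrt2$ generates the real quartic subfield of $\QQ(\zeta_{16})$, and hence it does not lie in $k$.

(ii) We take $k=\Qab$. The norm of $\beta-1$ from $k(\beta)$ to $k$ is $1-\sqrt2$, which is not a square in $k$. It remains to exclude an equation
\[
(\beta-1)/\beta=1-\beta/\sqrt2=(s+t\beta)^2,\qquad s,t\in k.
\]
On taking traces and norms, we would obtain $s^2+\sqrt2t^2=1$ and $s^2-\sqrt2t^2=\nu$ with $\nu^2=1-1/\sqrt2$. Hence $1+\nu=2s^2$ would be a square in $k$. But the conjugates of $\nu$ are the four real numbers $\pm(1\pm1/\sqrt2)^{1/2}$, so that $1+\nu$ has conjugates of both signs.

(iii) We take again $k=\Qab$, in which $i$ is a square. The number $t=i(1-\xi)/(1+\xi)$ is totally real. The automorphism $\xi\mapsto\xi^{1+N/2}=-\xi$ of $\QQ(\zeta)$ fixes $\zeta_8$, and it sends $t$ to $-1/t$. Therefore each of $t$ and $t\sqrt2$ has conjugates of both signs.
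\end{proof}

For $\varepsilon\in\FF_2^B$, let $L_\varepsilon\in\spv$ be the matrix with entries
\[
L_\varepsilon(\theta,\xi)=L_\varepsilon(\xi,\theta)=\varepsilon(\theta/\xi),\qquad\theta\in B,\ \xi\in A,
\]
and with all other off-diagonal entries zero. Let $p\in\cP_2\subset\FF_2^B$ be the function $j\mapsto j\bmod 2$.

\begin{proposition}\label{prop:kummer}
The space $\fw$ has the following properties.
\begin{itemize}
\item[(i)] If $N\geq8$, then $L_\varepsilon\in\fw$ for all $\varepsilon\in\cP_{N/2+1}$. If $N=4$, then $L_\varepsilon\in\fw$ for all $\varepsilon\in\cP_2$, and there is $Z\in\spv$, supported on $A\times A$, such that $L_\varepsilon+p\wedge\one_B+Z\in\fw$ for all $\varepsilon\in\cP_3\setminus\cP_2$.
\item[(ii)] Let $u\in V_A$. If $Xu\in V_A$ and $X'Xu\in V_A$ for all $X,X'\in\fw$, then $u=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We first assume that $N\geq8$. Then $\alpha^4-1$ is not a square in $K$. For $N=8$ this is Lemma \ref{lem:squares} (i). For $N\geq16$ it follows from Lemma \ref{lem:squares} (ii), since $\beta-1=\alpha^{N/4}-1$ is up to sign a product of conjugates of $\alpha^4-1$.

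Let $k=\QQ(\zeta)$. Let $F$ be the field generated over $K$ by the square roots of all differences of two elements of $A$ and of all differences of two elements of $B$. It is Galois over $\QQ$. It contains $\sqrt\zeta$, because $\zeta$ is a quotient of two differences of elements of $B$. It is abelian over $k$, because it lies in the compositum of the Kummer extension $k(\sqrt\alpha)$ and of quadratic extensions of $k$.

We claim that $\alpha^2-1$ is not a square in $F$. Otherwise $K(\sqrt{\alpha^2-1})$ would be Galois over $k$. The group $\mathrm{Gal}(K/k)$ contains $\alpha\mapsto i\alpha$, since $i\in\mu_{N/2}$. Thus $(\alpha^2-1)(-\alpha^2-1)=1-\alpha^4$ would be a square in $K$, which is false.

For $\sigma\in G_F$ we define $\varepsilon_\sigma\in\FF_2^B$ by $\varepsilon_\sigma(\theta)=\chi_\sigma(\theta-1)$. Every $\xi\in A$ is a square in $F$, and $\theta-\xi=\xi(\theta/\xi-1)$. Hence \eqref{eq:entries} gives $X_\sigma=L_{\varepsilon_\sigma}$. The $\varepsilon_\sigma$ form a subspace $E$ of $\FF_2^B$, whose orthogonal complement in $\FF_2^B$ is
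\[
E^\perp=\Bigl\{v\subseteq B:\ \prod_{\theta\in v}(\theta-1)\text{ is a square in }F\Bigr\}.
\]
This space is stable under $\mathrm{Gal}(K/\QQ)$, and therefore $E^\perp=\cP_n$ for some $n$ by Lemma \ref{lem:flag} (ii). Our claim shows that it does not contain the element $\{\alpha,-\alpha\}$ of $\cP_{N/2}$. Thus $n<N/2$, and we conclude that $E\supseteq\cP_{N/2+1}$.

We now assume that $N=4$, so that $K=\QQ(i,\beta)$ contains $\zeta_8$. We write $\sim$ for equality modulo squares in $K^\times$, and we put $c=\sqrt2-1$. We have $i\sim\sqrt2\sim1$. The identities $1\pm i=\sqrt2\zeta_8^{\pm1}$ and $\sqrt2c=-\zeta_8^{-1}(1-\zeta_8)^2$ show that $1\pm i\sim c$. Further,
\begin{equation}\label{eq:four}
(\theta-1)(-\theta-1)=1-\theta^2\sim c,\qquad\theta\in B.
\end{equation}
The four numbers $c$, $\beta$, $\beta-1$, $i\beta-1$ are independent modulo squares. To see this, we note that their norms to $\QQ(\zeta_8)$ are $c^2$, $-\sqrt2$, $-c$, $1/c$, and that none of $c$, $\sqrt2$, $c\sqrt2$ is a square in $\QQ(\zeta_8)$. So a product of some of them which is a square takes the form $c^a((\beta-1)(i\beta-1))^b$ with $a,b\in\{0,1\}$. Its norm to $\QQ(\beta)$ is $c^{-b}$ times a square. Lemma \ref{lem:squares} (i) now gives first $b=0$ and then $a=0$.

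Let $\varepsilon\in\cP_3$. Then $\lambda=\varepsilon(\theta)+\varepsilon(-\theta)$ does not depend on $\theta$, and $\lambda=0$ exactly when $\varepsilon\in\cP_2$. By the independence and by \eqref{eq:four}, there is $\sigma\in G_K$ with
\[
\chi_\sigma(\beta)=0,\qquad\chi_\sigma(c)=\lambda,\qquad\chi_\sigma(\theta-1)=\varepsilon(\theta)\quad(\theta\in B).
\]
For distinct $\theta,\theta'\in B$ we obtain $\chi_\sigma(\theta-\theta')=\lambda(p(\theta)+p(\theta'))$. Let $Z\in\spv$ be the matrix whose non-zero off-diagonal entries are at the pairs $\xi,\xi'\in A$ with $\xi/\xi'=\pm i$. Then \eqref{eq:entries} gives $X_\sigma=L_\varepsilon+\lambda(p\wedge\one_B+Z)$, as desired.

(ii) Let $M$ be the space of all subsets $u\subseteq\mu_N$ of even cardinality such that $\prod_{\xi\in u}(\theta-\xi)$ is a square in $K$ for every $\theta\in B$. It is stable under translations, since
\[
\prod_{\xi\in u}(\theta-\eta\xi)=\eta^{|u|}\prod_{\xi\in u}(\theta/\eta-\xi),\qquad\eta\in\mu_N.
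\]
The subsets $\mu_{N/2}\in\cP_2$ and $\mu_{N/4}\in\cP_4$ give at $\theta=\alpha$ the products $\sqrt2-1$ and $\beta-1$. Thus Lemmas \ref{lem:flag} and \ref{lem:squares} show that $M\subseteq\cP_1$ if $N\leq 8$, and that $M\subseteq\cP_3$ if $N\geq16$.

Let $u$ be as in the statement. For $\sigma\in G_K$ and $\theta\in B$ we have
\[
0=(X_\sigma u)(\theta)=\sum_{\xi\in u}\chi_\sigma(\theta-\xi),
\]
and hence $u\in M$. The same argument shows that $Xu\in M$ for all $X\in\fw$. If $N\leq8$, then $u$ is constant on $\mu_N$. Since $-1\notin A$, this gives $u=0$.

Suppose that $N\geq16$ and $u\neq0$. Every element of $\cP_3$ is a union of an even number of cosets of $\mu_{N/4}$. In particular it is stable under $\xi\mapsto-\xi$. The set $u$ does not contain the trivial coset, since $-1\notin A$. It therefore contains two of the other three cosets, and hence it contains a primitive $N$-th root of unity $\xi$. We put $q(x)=\prod_{e\in R\setminus u}(x-e)$. The rows of $X_\sigma$ sum to zero, and so \eqref{eq:entries} gives
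\[
(X_\sigma u)(\pm\xi)=\chi_\sigma(q(\pm\xi)).
\]
These two values agree for all $\sigma\in G_K$, because $X_\sigma u\in M$. Thus $q(\xi)/q(-\xi)$ is a square in $K$. On the other hand, $q(x)$ is the product of $x-1$ and of a polynomial in $x^2$, so that $q(\xi)/q(-\xi)=(1-\xi)/(1+\xi)$. This contradicts Lemma \ref{lem:squares} (iii).
\end{proof}

\section{Symplectic groups with given reduction modulo four}\label{sec:group}

Here we show that Proposition \ref{prop:kummer} forces $H=\rho_2(G_K)$ to contain a congruence subgroup. We begin with a lemma on the congruence filtration and with some matrix identities.

For $n\geq2$, let $\fg_n$ be the set of reductions modulo $2$ of the matrices $S$ over $\ZZ_2$ such that $1+2^nS\in H\cap\Sp_{2g}(\ZZ_2)$. This is a subspace of $\spv$. On taking squares and commutators in $H$, we obtain the usual inclusions
\begin{equation}\label{eq:filtration}
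\fg_n\subseteq\fg_{n+1},\quad[\fw,\fw]\subseteq\fg_2,\quad[\fw,\fg_n]\subseteq\fg_{n+1},\quad[\fg_m,\fg_n]\subseteq\fg_{m+n}.
\end{equation}
We shall often use them without mention.

\begin{lemma}\label{lem:level}
If $m\geq 2$ and $V\wedge V\subseteq\fg_m$, then $H$ contains $\Gamma(2^{2m+1})$.
\end{lemma}

\begin{proof}
Let $\langle\ ,\ \rangle$ be the symplectic form on $\ZZ_2^{2g}$ and let $u$ be a member of a symplectic basis. Since $g\geq2$, there are $w_1,w_2$ orthogonal to $u$ with $\langle w_1,w_2\rangle=1$. We define elements of $\mathfrak{sp}_{2g}(\ZZ_2)$ by
\[
t_u(z)=\langle z,u\rangle u,\qquad s_r(z)=\langle z,u\rangle w_r+\langle z,w_r\rangle u\quad(r=1,2).
\]
They satisfy $[s_1,s_2]=-2t_u$. The reduction of $s_r$ lies in $V\wedge V$. Hence $H\cap\Sp_{2g}(\ZZ_2)$ contains elements $1+2^m(s_r+2Y_r)$, and $Y_r$ reduces to an element of $\spv$ because $m\geq2$. The commutator of these two elements is congruent modulo $2^{2m+2}$ to
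\[
1+2^{2m+1}\bigl(t_u+[Y_1,s_2]+[s_1,Y_2]\bigr).
\]
The two brackets reduce to elements of the ideal $V\wedge V$, which is contained in $\fg_{2m+1}$. Thus the reduction of $t_u$ lies in $\fg_{2m+1}$. As $u$ runs through the basis, these reductions span $\spv$ modulo $V\wedge V$. We deduce that $\fg_n=\spv$ for all $n\geq2m+1$, and the lemma follows since $H$ is closed.
\end{proof}

For any even $d\in\FF_2^B$ we define
\[
D_d=\mathrm{diag}(d)+d\,\one^t+\one\, d^t\in\spv,
\]
and we put $D=D_{\one_B}$. For $v\in V$ we have $D_dv=[dv]$, where $dv$ is the pointwise product. In particular $D_d$ annihilates $V_A$ and it has image in $V_B$.

\begin{lemma}\label{lem:identities}
Let $d,d',\varepsilon\in\FF_2^B$ be even.
\begin{itemize}
\item[(i)] It holds $[D_d,D_{d'}]=d\wedge d'$.
\item[(ii)] It holds $D=L_{\one_B}$, and $\Pi=D^2$ is the orthogonal projection of $V$ onto $V_B$.
\item[(iii)] Define $\varepsilon^*\in\FF_2^B$ by $\varepsilon^*(\theta)=\sum_{\xi\in A}\varepsilon(\theta/\xi)$. Then $L_\varepsilon+[D,L_\varepsilon]=D_{\varepsilon^*}$. The map $\varepsilon\mapsto\varepsilon^*$ is a bijection of $\cP_n$ for each $n<N$.
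\end{itemize}
\end{lemma}

\begin{proof}
For $v\in V$ we compute $D_dD_{d'}v=[dd'v]+(d',v)d$, which gives (i). The first assertion of (ii) follows on comparing off-diagonal entries. If $v\in V_B$, then the constant value of $v$ on $A$ is $(\one_B,v)$, because $v$ is even and $|A|$ is odd. Hence $Dv=v+(\one_B,v)\one_B$, and then $D^2v=v$.

To prove (iii), we write $L_\varepsilon=\mathrm{diag}(\varepsilon^*)+O$ with $O$ the off-diagonal part. The diagonal entries on $A$ vanish, since $\varepsilon$ is even. We have
\[
[\mathrm{diag}(\one_B),L_\varepsilon]=O,\qquad L_\varepsilon\one=0,\qquad L_\varepsilon\one_B=\varepsilon^*.
\]
Therefore $[D,L_\varepsilon]=O+\varepsilon^*\one^t+\one(\varepsilon^*)^t$, and this gives the formula. The map $\varepsilon\mapsto\varepsilon^*$ is a sum of an odd number of translations, and hence it is given by a unit of the local ring $\FF_2[\ZZ/N\ZZ]$.
\end{proof}

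\begin{proposition}\label{prop: group}
The group $H$ contains $\Gamma(2^{205})$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:level} it suffices to show that $V\wedge V\subseteq\fg_{102}$. We treat in turn $V_B\wedge V_B$, $V_A\wedge V_B$ and $V_A\wedge V_A$. We write $\cP=\cP_{N/2+1}\subset\FF_2^B$. This space contains $\one_B$. It consists of even vectors, since $N/2+1<N$, and thus it is a subspace of $V_B$.

\emph{Step 1.} We claim that for every $d\in\cP$ there is a matrix $Z_d\in\spv$, supported on $A\times A$, such that
\[
\widetilde D_d=D_d+Z_d\in\fw+\fg_3,
\]
and such that the $Z_d$ commute with each other. We note that an element of $\spv$ supported on $A\times A$ annihilates $V_B$ and has image in $V_A$. It therefore commutes with all $D_d$ and with $V_B\wedge V_B$.

Proposition \ref{prop:kummer} (i) gives $D=L_{\one_B}\in\fw$. If $L_\varepsilon\in\fw$, then Lemma \ref{lem:identities} (iii) shows that $D_{\varepsilon^*}\in\fw+\fg_2$. This proves the claim with $Z_d=0$, except when $N=4$ and $d=\varepsilon^*$ with $\varepsilon\in\cP_3\setminus\cP_2$. In that case we use $X=L_\varepsilon+p\wedge\one_B+Z\in\fw$. The matrix $D$ commutes with $Z$. It also commutes with $p\wedge\one_B$ by \eqref{eq:wedge}, since it fixes $p$ and $\one_B$. Hence
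\[
D_d+p\wedge\one_B+Z=X+[D,X]\in\fw+\fg_2.
\]
We already know that $D_p\in\fw+\fg_2$, so that $p\wedge\one_B=[D_p,D]\in\fg_3$. Thus we can take $Z_d=Z$.

\emph{Step 2.} Let $d,d'\in\cP$ and $v\in V_B$. Lemma \ref{lem:identities} (i) gives $d\wedge d'=[\widetilde D_d,\widetilde D_{d'}]\in\fg_6$. From \eqref{eq:wedge} we obtain
\begin{align*}
[\widetilde D_d,\one_B\wedge d']&=d\wedge d'+\one_B\wedge[dd'],\\
[\widetilde D_d,\one_B\wedge v]&=d\wedge v+\one_B\wedge D_dv,\\
[\widetilde D_d,d'\wedge v]&=[dd']\wedge v+d'\wedge D_dv.
\end{align*}
The vectors $[dd']$ span $V_B$ by Lemma \ref{lem:flag} (iii). So the first identity shows that $\one_B\wedge V_B\subseteq\fg_9$. The second one then gives $\cP\wedge V_B\subseteq\fg_{12}$, and the third one gives
\begin{equation}\label{eq:BB}
V_B\wedge V_B\subseteq\fg_{15}.
\end{equation}

\emph{Step 3.} Let $U\subseteq V_A$ be the span of the vectors $(Xv)_A$ with $X\in\fw$ and $v\in V_B$. We show that
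\begin{equation}\label{eq:UB}
U\wedge V_B\subseteq\fg_{48}.
\end{equation}
In characteristic two we have $[\Pi,Y]=[D,[D,Y]]$ for all $Y\in\spv$. Let $(v_r)$ and $(v_r^*)$ be dual bases of $V_B$, and let $X\in\fw$. Then
\[
[\Pi,X]=\sum_r(Xv_r^*)_A\wedge v_r\in\fg_3,
\]
since both sides are the off-diagonal block part of $X$ with respect to $V=V_A\oplus V_B$. For $Y\in V_B\wedge V_B$, $x\in V_A$ and $v\in V_B$ it holds $[Y,x\wedge v]=x\wedge Yv$.

Let $v,z\in V_B$ be orthogonal. Since $\dim V_B\geq4$, there are $w,w'\in V_B$ with $(w,v)=(w',z)=0$ and $(w,w')=1$. The product $(z\wedge w)(w'\wedge v)$ is the map $y\mapsto(v,y)z$. Therefore \eqref{eq:BB} gives
\[
(Xv)_A\wedge z=\bigl[z\wedge w,[w'\wedge v,[\Pi,X]]\bigr]\in\fg_{33}.
\]
Now let $v,v'\in V_B$ be arbitrary. We choose a non-zero $z\in V_B$ orthogonal to both, and then $w''\in V_B$ with $(w'',z)=1$. We have $(v'\wedge w'')z=v'$, and one more bracket shows that $(Xv)_A\wedge v'\in\fg_{48}$. This proves \eqref{eq:UB}.

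\emph{Step 4.} For $x\in U$, $v\in V_B$ and $X\in\fw$ we deduce from \eqref{eq:wedge} and \eqref{eq:UB} that
\[
(Xx)_A\wedge v+x\wedge(Xv)_B=[\Pi,[X,x\wedge v]]\in\fg_{51}.
\]
The second term on the left lies in $\fg_{48}$. Hence $U'\wedge V_B\subseteq\fg_{51}$, where $U'$ is the span of $U$ and of the vectors $(Xx)_A$ with $X\in\fw$ and $x\in U$.

We claim that $U'=V_A$. The elements of $\fw$ are self-adjoint. Thus a vector $u\in V_A$ is orthogonal to $U$ if and only if $Xu\in V_A$ for all $X\in\fw$. If $u$ is orthogonal to $U'$, then in addition every $Xu$ is orthogonal to $U$, and hence $X'Xu\in V_A$ for all $X,X'\in\fw$. Proposition \ref{prop:kummer} (ii) then gives $u=0$. This proves the claim, and we obtain $V_A\wedge V_B\subseteq\fg_{51}$.

Finally, let $x,y\in V_A$ and choose $v,w\in V_B$ with $(v,w)=1$. Then
\[
x\wedge y+(x,y)\,v\wedge w=[x\wedge v,y\wedge w]\in\fg_{102}.
\]
Together with \eqref{eq:BB} this shows that $V_A\wedge V_A\subseteq\fg_{102}$, and the proposition follows.
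\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of the Theorem]
The polynomial in \eqref{eq:curve} is monic of degree $2g+1$ and it divides $(x^N-2)(x^N-1)$. The latter polynomial is separable modulo every odd prime. Hence $C_g$ has genus $g$ and good reduction outside $2$. Statement (i) follows from Proposition \ref{prop: group}.

To prove (ii), we first assume that $g\geq2$. The multiplier of $\rho_2$ is surjective, and thus (i) shows that $\rho_2(G_\QQ)$ is open in $\GSp_{2g}(\ZZ_2)$. We now use the main theorem of Cadoret \cite{Ca}. It concerns an abelian scheme over a smooth, separated and geometrically connected variety $Y$ over a number field, and a closed point $y$ of $Y$. If for one prime $\ell$ the $\ell$-adic Galois image of the fibre at $y$ is open in the $\ell$-adic image of $\pi_1(Y)$, then the adelic Galois image of this fibre is open in the adelic image of $\pi_1(Y)$.

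We take for $Y$ a geometrically connected component, over $\QQ(J_g[4])$, of the moduli scheme of principally polarized abelian varieties of dimension $g$ with level $4$ structure. We take the universal abelian scheme over $Y$, and for $y$ a point defined by $J_g$. The adelic image of $\pi_1(Y)$ is open in $\GSp_{2g}(\widehat\ZZ)$. Indeed, it contains the principal congruence subgroup of level $4$ of $\Sp_{2g}(\widehat\ZZ)$ and its multiplier has open image. We conclude that $\rho(G_\QQ)$ is open.

It remains to consider $g=1$. The curve $y^2=(x^2-2)(x-1)$ has $j$-invariant $2^5\cdot7^3$, which is not among the thirteen rational $j$-invariants with complex multiplication. Hence (ii) follows from Serre's open image theorem \cite{Se}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Every endomorphism of $J_g$ over $\overline\QQ$ commutes with an open subgroup of $\rho_2(G_\QQ)$, and hence with an open subgroup of $\GSp_{2g}(\ZZ_2)$. It therefore acts as a scalar on the Tate module, and so the geometric endomorphism ring of $J_g$ is $\ZZ$. By the theorem, $J_g$ is Galois generic and it has good reduction outside $2$. By \cite{Fo,Ab}, no non-zero abelian variety over $\QQ$ has good reduction at all primes. This proves (i).

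Good reduction implies that $\rho_\ell$ is unramified outside $2$, $\ell$ and $\infty$. The field $\QQ(J_g[2])=\QQ(\zeta_N,2^{1/N})$ has degree a power of $2$, and thus $\rho_2(G_\QQ)$ is a pro-$2$ group. Together with the theorem this gives (ii). Finally, an open subgroup of $\GSp_{2g}(\widehat\ZZ)$ contains the factor $\GSp_{2g}(\ZZ_\ell)$ for all but finitely many $\ell$, and we obtain (iii).
\end{proof}

\end{document}
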